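\documentclass[a4paper,11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\Dd}{\mathscr{D}}
\newcommand{\Xx}{\mathscr{X}}
\newcommand{\Oo}{\mathcal{O}}
\DeclareMathOperator{\girth}{girth}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}

\newtheorem{Theo}{Theorem}[section]
\newtheorem{Prop}[Theo]{Proposition}
\newtheorem{Lem}[Theo]{Lemma}
\newtheorem{Cor}[Theo]{Corollary}

\title{Regular graphs of large girth that are far from bipartite}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Ramanujan graphs of Lubotzky--Phillips--Sarnak, Margulis and Morgenstern have girth at least about $\frac43\log_q|G|$ when they are bipartite. In the non-bipartite case the known bound is half as large. We show that this loss can be avoided. For every prime power $q$ we give an explicit infinite family of $(q+1)$-regular non-bipartite Ramanujan Cayley graphs of girth greater than $\frac43\log_q|G|$. For every $d\ge2$ this yields explicit $(d+1)$-regular two-sided expanders of girth at least $1.22\log_d|G|-8$, beyond the Erd\H os--Sachs bound. We also show that the record constant $\frac85$ is approached by graphs that are far from bipartite. For every $\varepsilon>0$ and all large $d$ there are arbitrarily large $(d+1)$-regular graphs of girth at least $(\frac85-\varepsilon)\log_d|G|$ whose non-trivial eigenvalues all lie in $[-\varepsilon d,\varepsilon d]$.
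\end{abstract}

\section{Introduction}

Let $G$ be a $(d+1)$-regular graph with $d\ge2$. Counting the vertices in a ball gives the Moore bound
\[
\girth(G)\le 2\log_d|G|+2 .
\]
The \emph{constant} of an infinite family $\{G_n\}$ of such graphs is $\liminf_n\girth(G_n)/\log_d|G_n|$.

Write $\lambda(G)$ for the norm of the adjacency operator on the functions of sum zero. Then $\lambda(G)<d+1$ exactly when $G$ is connected and not bipartite, and $G$ is a \emph{non-bipartite Ramanujan graph} when $\lambda(G)\le2\sqrt d$. A family of \emph{two-sided expanders} is one in which $\lambda(G_n)$ stays bounded away from $d+1$. A single odd cycle can be created by a local change, so $\lambda$ is a better measure of non-bipartiteness than the presence of odd cycles. It also controls the chromatic number, through Hoffman's bound $\chi(G)\ge1+(d+1)/\lambda(G)$.

The following constants are known.
\begin{enumerate}
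\item The constant $1$ is reached in every degree (Erd\H os and Sachs \cite{ES}).
\item Bipartite Ramanujan graphs reach $\frac43$ when $d$ is an odd prime \cite{LPS,Ma} or an odd prime power \cite{Mo}. By discarding generators, Dahan \cite{Da} obtained bipartite families with constants between $1.06$ and $\frac43$ for the $d\ge10$ that are not prime powers.
\item The record is $\frac85$, for $d$ the cube of a prime power. It is due to Double Agent (2026). We know this result through its statement in \cite[Lemma~5]{KR}, which makes no claim about eigenvalues.
\item For the non-bipartite Ramanujan graphs of \cite{LPS,Ma,Mo} the proved constant is $\frac23$. The bound for the non-bipartite graphs of \cite{Da} is likewise half of the bipartite one.
\end{enumerate}
We know of no earlier family of two-sided expanders, in any degree, with constant greater than $1$. Our first theorem provides such families in all degrees, and doubles the constant for non-bipartite Ramanujan graphs.

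\begin{Theo}\label{th:1}
\begin{enumerate}
\item[(a)] For every prime power $q$ there is an explicit infinite family of $(q+1)$-regular Cayley graphs $G$ with
\[
\lambda(G)\le2\sqrt q\qquad\text{and}\qquad \girth(G)>\tfrac43\log_q|G| .
\]
\item[(b)] Let $d\ge2$, let $q$ be the least prime power with $q\ge d$, and put $c(d)=\frac43\log_qd$. There is an explicit infinite family of $(d+1)$-regular graphs $G$ with
\[
\lambda(G)\le2\sqrt q+q-d<d+1\qquad\text{and}\qquad\girth(G)\ge c(d)\log_d|G|-8 .
\]
Here $c(d)>1.22$ for all $d$, and $c(d)\to\frac43$ as $d\to\infty$.
\end{enumerate}
\end{Theo}

If we ask for less than the Ramanujan bound, we can come arbitrarily close to the record for unrestricted graphs.

\begin{Theo}\label{th:2}
For every $\varepsilon>0$ there is $d_0$ such that, for every $d\ge d_0$, there is an infinite family of $(d+1)$-regular graphs $G$ with
\[
\lambda(G)\le\varepsilon d\qquad\text{and}\qquad\girth(G)\ge\left(\tfrac85-\varepsilon\right)\log_d|G| .
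\]
In particular these graphs have chromatic number greater than $1/\varepsilon$.
\end{Theo}

The graphs of Theorem~\ref{th:1}(a) also give smaller explicit graphs of large girth and large chromatic number. The exponent of $k$ below is about $\frac32g$, against about $3g$ from the bounds of \cite{LPS}.

\begin{Cor}\label{cor}
For all $k,g\ge3$ there is an explicit graph of girth at least $g$ and chromatic number greater than $k$, with at most $(8k^2)^{3g/4+12}$ vertices.
\end{Cor}

We do not improve the constant $\frac85$ for unrestricted graphs, nor the upper bound $2$. What we prove is that the constants $\frac43$ and (in large degree) $\frac85$ do not depend on bipartiteness.

\paragraph{The main inequality}
Let $q$ be a power of the prime $p$. Put $R=\F_q[x]$ and $w=1-x$. Let $A=\F_{q^2}[\tau]$ be the skew polynomial ring with $\tau a=a^q\tau$ for $a\in\F_{q^2}$. We identify its centre with $R$ by setting $x=\tau^2$. The generators are the $q+1$ elements
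\[
s_u=1+u\tau,\qquad u\in\F_{q^2},\quad u^{q+1}=1 .
\]
They satisfy $s_us_{-u}=w$.

Let $j\ge1$, let $N\in R$ be squarefree and prime to $xw$, and let $I=\tau^jNA$. Denote by $Q_I$ the group $(A/I)^\times$ modulo the scalars coming from $R$. In $Q_I$ the inverse of $s_u$ is $s_{-u}$, so the generators are involutions when $q$ is even. Let $G_I$ be the Cayley graph, with respect to the $s_u$, of the subgroup of $Q_I$ that they generate. This is Morgenstern's construction \cite{Mo}, written with skew polynomials. The new point is the choice of the level $I$.

\begin{Prop}[main inequality]\label{prop:main}
\begin{enumerate}
\item[(i)] Let $q$ be odd, let $m\ge1$ satisfy $p\nmid\binom{2m}m$, and suppose that $w$ is a square modulo $N$. For $I=\tau^{m+1}NA$,
\[
\girth(G_I)\ge2m+1,\qquad |G_I|\le q^{\lceil3m/2\rceil+3\deg N}.
\]
\item[(ii)] Let $q$ be even, let $s\ge1$ be odd, and let $N=w^{2s}+w^s+1$. For $I=\tau NA$,
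\[
\girth(G_I)\ge8s+1,\qquad|G_I|\le q^{6s}.
\]
\end{enumerate}
In both cases $G_I$ is simple and $(q+1)$-regular, and $\lambda(G_I)\le2\sqrt q$.
\end{Prop}

In (ii), $N$ divides $w^{3s}+1$ and $3s$ is odd, so $N$ is squarefree. It takes the value $1$ at $w=0$ and at $w=1$, so it is prime to $xw$. Finally $w\equiv w^{3s+1}$ is a square modulo $N$.

\paragraph{The main inequality implies Theorem~\ref{th:1}}
For $q$ even, part (a) follows at once from (ii). For $q$ odd take $N=1$ and $m=p^a$, so that $\binom{2m}m\equiv2\pmod p$ by Lucas' theorem. Then $\frac43\log_q|G_I|\le2m+\frac23<\girth(G_I)$.

For (b) we may assume $d<q$, so that $q\ge7$. As in \cite{Da}, we delete a $(q-d)$-regular spanning subgraph of $G_I$. This does not lower the girth, and it raises $\lambda$ by at most $q-d$. When $q$ is even we delete $q-d$ generators. When $q$ is odd we delete pairs $\{s_u,s_{-u}\}$, and also one perfect matching if $q-d$ is odd.

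To provide that matching, let $\xi$ generate $\F_{q^2}^\times$, and put $\zeta=\xi^2$ and $w_0=4\zeta/(1+\zeta)^2$. The order $(q^2-1)/2$ of $\zeta$ is even and exceeds $q+1$. Hence $\zeta+\zeta^{-1}\notin\F_q$ and $w_0\notin\F_q$. Take for $N$ the minimal polynomial of $1-w_0$. Then $R/N=\F_{q^2}$, and $w\equiv w_0$ is a square there. In $A/NA\simeq M_2(\F_{q^2})$ the element $s_1$ has trace $2$ and determinant $w_0$, so its eigenvalues $2/(1+\zeta)$ and $2\zeta/(1+\zeta)$ have ratio $\zeta$. Thus $s_1$ has even order in $Q_I$, and its edges split into two perfect matchings. Since $\deg N=2$, part (i) gives $\girth(G_I)>\frac43\log_q|G_I|-8$, and $\frac43\log_q|G_I|=c(d)\log_d|G_I|$.

For $d\ge25$ one has $q<1.2\,d$ by \cite{Na}. This gives $c(d)>1.26$ and $2\sqrt q+q-d<0.64\,d$. The remaining pairs $(d,q)$ are
\[
(6,7),\ (10,11),\ (12,13),\ (14,16),\ (15,16),\ (18,19),\ (20,23),\ (21,23),\ (22,23),\ (24,25).
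\]
Both inequalities hold for each of them, and the smallest constant is $c(6)=1.227\ldots$. The limit of $c(d)$ follows from the prime number theorem. This proves Theorem~\ref{th:1}.

For Corollary~\ref{cor}, use (ii) with $q$ the power of $2$ in $[4k^2,8k^2)$ and $s$ the least odd integer with $8s+1\ge g$. Then $6s\le\frac34g+12$, and Hoffman's bound gives $\chi>\sqrt q/2\ge k$.

\section{Proof of the main inequality}\label{sec:2}

\subsection{Quaternions and regular trees}

Let $F=\F_q(x)$ and $D=A\otimes_RF$. Every element of $A$ has the form $\gamma=a+b\tau$ with $a,b\in\F_{q^2}[x]$. If a bar denotes the $q$-th power map on coefficients, the reduced trace and norm are
\[
\Trd\gamma=a+\bar a,\qquad\Nrd\gamma=a\bar a-xb\bar b .
\]
The algebra $D$ is a quaternion division algebra, ramified at $x=0$ and $x=\infty$. At a finite place $y$ other than $x=0$, the completion $A_y$ is the ring of $2\times2$ matrices over $R_y$. In particular $A/NA\simeq M_2(R/N)$.

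Put $\bG=D^\times/F^\times$, viewed as an algebraic group. Let $v$ be the place $w=0$, and let $T$ be the $(q+1)$-regular tree of $\bG(F_v)=PGL_2(F_v)$. For a finite place $y$, let $K_y$ be the image in $\bG(F_y)$ of $\{a\in A_y^\times: a-1\in IA_y\}$. Let $K_\infty$ be the compact group $\bG(F_\infty)$, and put $K=\prod_yK_y$. The group $K_v$ is the stabilizer of a vertex $o$ of $T$. Set
\[
\Gamma_I=\{\gamma\in\bG(F):\ \gamma\in K_y\text{ for all }y\ne v\}.
\]
Call a word $s_{u_1}\cdots s_{u_\ell}$ \emph{reduced} if $u_{i+1}\ne-u_i$ for all $i$. The next lemma is standard.

\begin{Lem}\label{lem:tree}
The $s_u$ generate $\Gamma_{\tau A}$, and this group acts simply transitively on the vertices of $T$. A non-empty reduced word is never central in $A$. For every $I$ one has $G_I\simeq\Gamma_I\backslash T$.
\end{Lem}

\begin{proof}
Since $\Nrd s_u=w$ and $s_u\equiv1\bmod\tau$, each $s_u$ lies in $\Gamma_{\tau A}$ and sends $o$ to a neighbour. If $s_uo=s_{u'}o$, then $w$ divides
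\[
s_{-u}s_{u'}=1+(u'-u)\tau-u\bar u'x,
\]
which forces $u=u'$. So the $s_u$ reach all $q+1$ neighbours of $o$, and they generate a vertex-transitive group.

Suppose that $\gamma\in\Gamma_{\tau A}$ fixes $o$. As $R$ is principal, $\gamma$ has a representative in $A^\times=\F_{q^2}^\times$. The condition at $x=0$ puts this representative in $\F_q^\times$, so $\gamma=1$.

Hence $T$ is the Cayley graph of $\Gamma_{\tau A}$, and reduced words correspond to non-backtracking paths from $o$. Finally, a word lies in $\Gamma_I$ exactly when it is congruent to a scalar modulo $I$.
\end{proof}

\subsection{Order and spectrum of the graphs $G_I$}

The group $Q_I$ is the product of $(A/\tau^jA)^\times$ modulo scalars and of $PGL_2(R/N)$. The second factor has at most $q^{3\deg N}$ elements. In the first factor the generators lie in the image of $1+\tau A$. For $j=m+1$ this image has $q^{2m-\lfloor m/2\rfloor}$ elements, and for $j=1$ it is trivial. This proves both bounds on $|G_I|$.

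For the eigenvalues we use the Jacquet--Langlands correspondence \cite{JL,BR} together with the Ramanujan conjecture over function fields \cite{Dr}, \cite[Th\'eor\`eme VI.10]{La}.

\begin{Theo}\label{th:JL}
Let $Q$ be a quaternion division algebra over a global function field, and let $\Pi$ be an irreducible unitary automorphic representation of $Q^\times$. Either $\Pi=\chi\circ\Nrd$ for an id\`ele class character $\chi$, or $\Pi_y$ is tempered at every place $y$ where $Q$ splits.
\end{Theo}

\begin{Lem}\label{lem:ram}
Suppose that $w$ is a square modulo $N$, and that $q$ is odd or $j=1$. Then $\lambda(G_I)\le2\sqrt q$.
\end{Lem}

\begin{proof}
By Lemma~\ref{lem:tree}, $G_I$ is one component of the graph that the Hecke operator at $v$ defines on the finite set $\bG(F)\backslash\bG(\A)/K$. By Theorem~\ref{th:JL}, each eigenvalue of $G_I$ either lies in $[-2\sqrt q,2\sqrt q]$ or equals $(q+1)\chi_v(w)$. Here $\chi$ is an id\`ele class character with $\chi^2=1$ such that $\chi\circ\Nrd$ is trivial on $K$.

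We check that $\chi_y(w)=1$ for all $y\ne v$.
\begin{itemize}
\item At $\infty$ the reduced norm is onto $F_\infty^\times$.
\item At a finite place not dividing $xwN$, every unit is the norm of an element of $A_y^\times$.
\item At a place dividing $N$, $w$ is a square times an element of $1+NR_y=\Nrd(1+NA_y)$.
\item At $x=0$, $w$ is a square if $q$ is odd. If $j=1$, then $w=\Nrd s_1$ with $s_1\in1+\tau A$.
\end{itemize}
As $\chi$ is trivial on $F^\times$, it follows that $\chi_v(w)=1$. So the only eigenvalue outside $[-2\sqrt q,2\sqrt q]$ is $q+1$. It is simple because $G_I$ is connected.
\end{proof}

\subsection{The girth}

Let $\gamma\in A$ be a reduced word of length $\ell\ge1$ with $\gamma\equiv z\bmod I$, where $z\in R$. We must bound $\ell$ from below. Put $t=\Trd\gamma$. The word $\gamma$ has degree $\ell$ in $\tau$ and constant term $1$, so
\begin{equation}\label{eq:basic}
\Nrd\gamma=w^\ell,\qquad\deg t\le\ell/2,\qquad t\equiv2\bmod x .
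\end{equation}
Taking the trace and the norm of $\gamma-z\in\tau^jNA$ gives
\begin{equation}\label{eq:cong}
t-2z\equiv0\bmod x^{\lceil j/2\rceil}N,\qquad z^2-tz+w^\ell\equiv0\bmod x^jN^2 .
\end{equation}
Moreover,
\begin{equation}\label{eq:nonzero}
t\ne2w^{\ell/2}\quad\text{if $\ell$ is even.}
\end{equation}
Indeed, equality would give $(\gamma-w^{\ell/2})^2=0$ in a division algebra, and $\gamma$ would be central.

For even $\ell$ the argument below is the classical one of \cite{LPS,Ma}. For odd $\ell$, the classical argument compares the degree of $t^2-4w^\ell$ with that of the modulus, and this loses a factor $2$. We use instead that $t$ must be a very good polynomial approximation to an algebraic function.

\paragraph{Odd characteristic}
Here $j=m+1$. By \eqref{eq:cong},
\[
t^2-4w^\ell=(t-2z)^2-4(z^2-tz+w^\ell)\equiv0\bmod x^{m+1}.
\]
Let $w^{1/2}\in1+x\F_q[[x]]$ be given by the binomial series. By \eqref{eq:basic}, $t+2w^{\ell/2}$ is a unit of $\F_q[[x]]$. Therefore
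\begin{equation}\label{eq:approx}
t\equiv2w^{\ell/2}\bmod x^{m+1}.
\end{equation}
If $\ell$ is even, $t-2w^{\ell/2}$ is a non-zero polynomial of degree at most $\ell/2$. Hence $\ell\ge2m+2$.

Suppose that $\ell=2k-1$ with $k\le m$. Multiplying \eqref{eq:approx} by $w^{m-k}$ shows that $2(1-x)^{m-1/2}$ agrees modulo $x^{m+1}$ with a polynomial of degree at most $m-1$. But the coefficient of $x^m$ in $(1-x)^{m-1/2}$ is
\[
(-1)^m\binom{m-1/2}{m}=\Bigl(-\frac14\Bigr)^m\binom{2m}m ,
\]
which is non-zero modulo $p$. This contradiction shows that $\ell\ge2m+1$.

\paragraph{Characteristic two}
Here $j=1$ and $N=w^{2s}+w^s+1$. By \eqref{eq:cong},
\begin{equation}\label{eq:two}
t=Nt_1\ \text{ with }\ x\mid t_1,\qquad tz\equiv z^2+w^\ell\bmod N^2 .
\end{equation}
In particular $z^2\equiv w^\ell\bmod N$, so $z$ is a unit modulo $N$. Since $N$ is squarefree and the characteristic is $2$, we have for $a\in R$
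\[
z^2\equiv a^2\bmod N\ \Longrightarrow\ z\equiv a\bmod N\ \Longrightarrow\ z^2\equiv a^2\bmod N^2 .
\]
If $\ell$ is even, take $a=w^{\ell/2}$. Then \eqref{eq:two} gives $xN^2\mid t$, and $t\neq0$ by \eqref{eq:nonzero}. Hence $\ell\ge8s+2$.

Suppose that $\ell=2k+1$ with $k<4s$. Since $w^{3s}\equiv1\bmod N$, we can take $a=w^{k+(3s+1)/2}$. Then \eqref{eq:two} becomes
\[
tz\equiv w^{2k+1}(w^{3s}+1)=w^{2k+1}(w^s+1)N\bmod N^2 .
\]
Let $f\in[0,3s)$ be the residue of $k-\frac{3s-1}2$ modulo $3s$. Dividing by $Nz$ gives
\[
t_1\equiv w^f(w^s+1)\bmod N .
\]
We have $\deg t_1\le k-2s<\deg N$, so $t_1$ is the remainder of the right-hand side on division by $N$. There are two cases.
\begin{itemize}
\item If $f\ge s$, then $w^s+1\equiv w^{2s}$ gives $t_1=w^{f-s}$. This contradicts $x\mid t_1$.
\item If $f<s$, then $t_1=w^f(w^s+1)$ has degree at least $s$, so $3s\le k<4s$. But then $k-\frac{3s-1}2$ lies in $[s,3s)$, contradicting $f<s$.
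\end{itemize}
Hence $\ell\ge8s+1$.

In both characteristics $\ell\ge3$, so $G_I$ is simple and $(q+1)$-regular. Together with Lemma~\ref{lem:ram}, this proves Proposition~\ref{prop:main}.\qed

\section{Two-sided expanders with constant close to $8/5$}

We first construct bipartite graphs with constant $\frac85$ that have a spectral gap and a polarity. Folding along the polarity destroys bipartiteness but may create short odd cycles. We then remove those cycles with a cover of small cost, built from the graphs of Section~\ref{sec:2}.

\begin{Prop}\label{prop:X}
Let $q$ be an odd prime and $\Delta=q^3+1$. There is $C=C(q)$ such that, for all large even $r$, there is a connected bipartite $\Delta$-regular graph $X$ with the following properties.
\begin{enumerate}
\item[(i)] $\girth(X)\ge8r$ and $|X|\le Cq^{15r}$.
\item[(ii)] $X$ has an automorphism $\theta$ of order $2$ that exchanges its two sides.
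\item[(iii)] Every eigenvalue of $X$ other than $\pm\Delta$ has absolute value at most $2\Delta/\sqrt q$.
\end{enumerate}
\end{Prop}

Part (i) recovers the constant and the degree of the record quoted in \cite{KR}, and we claim no novelty for it. We prove it because we need (ii) and (iii) for the same graphs.

\subsection{A unitary group and its tree}

In this section $F=\F_q(x)$, $E=\F_{q^2}(x)$, and $v$ is the place $\infty$, with uniformizer $\pi=1/x$. The extension $E_v/F_v$ is unramified and quadratic.

Let $P\in\F_q[x]$ be the minimal polynomial of a generator of $\F_{q^2}^\times$, and put $L=F(\sqrt x,\sqrt P)$. The place $P$ splits in $E$ into two places $P_1,P_2$. Since $x$ is not a square modulo $P$, the field $LE$ has local degree $4$ over $E$ at both of them.

Let $\Dd$ be the central division algebra of degree $4$ over $E$ with invariants $\frac14$ at $P_1$, $-\frac14$ at $P_2$, and $0$ elsewhere. It is split by $LE$, so it contains $LE$. Its corestriction to $F$ is trivial, so it has an involution $*$ that induces the non-trivial automorphism of $E/F$ \cite[Theorem~3.1]{KMRT}. We may choose $*$ to fix $L$ pointwise \cite[Theorem~4.14]{KMRT}.

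At $v$ we have $\Dd_v=\operatorname{End}(V)$, where $V$ is a $4$-dimensional hermitian space over $E_v$ and $*$ is the adjoint. As $P$ is a square in $F_v$, the eigenspaces of $\sqrt P$ give an orthogonal decomposition $V=V_1\perp V_2$ into planes. Accordingly
\[
L\otimes F_v=F_v(\sqrt x)\times F_v(\sqrt x).
\]
Let $h\in L^\times$ have components $h_1,h_2$. Replacing $a^*$ by $h^{-1}a^*h$ gives another involution fixing $L$, and multiplies the discriminant of $V_i$ by the norm of $h_i$. Since $F_v(\sqrt x)/F_v$ is ramified, these two norms can have valuations of any parities. We may therefore assume that $V_1$ is hyperbolic and $V_2$ is anisotropic.

Now let $\bG=SU(\Dd,*)$. This group is simply connected, absolutely almost simple and anisotropic over $F$. The group $\bG(F_v)=SU(V)$ has rank one, and its Bruhat--Tits tree $T$ has the following description \cite{Ti}.
\begin{itemize}
\item The vertices are the lattices $M\subset V$ with $\pi M^\vee\subset M\subset M^\vee$, where $M^\vee$ is the dual lattice. The \emph{type} $\dim_{\F_{q^2}}M^\vee/M$ is $1$ or $3$.
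\item Two vertices are adjacent when one contains the other, and the quotient then has length one. The neighbours of a vertex correspond to the isotropic lines of a $3$-dimensional hermitian space over $\F_{q^2}$. So $T$ is $\Delta$-regular.
\item The group $SU(V)$ is transitive on the vertices of each type, and the stabilizer of a vertex is transitive on each sphere around it.
\end{itemize}

The element $\delta=1/\sqrt x\in L$ satisfies $\delta^*=\delta$ and $\delta^2=\pi$, so it normalizes $\bG(F)$. Put $\theta(M)=\delta M^\vee$. Then $\theta(M)^\vee=\delta^{-1}M$. It follows that $\theta$ is an automorphism of $T$ of order $2$ that exchanges the two types. Also $\theta(gM)=\delta g\delta^{-1}\theta(M)$ for $g\in SU(V)$.

Choose an $\F_{q^2}[x]$-order $\Oo\subset\Dd$ with $\delta\Oo\delta^{-1}=\Oo$, for instance the intersection of any order with its conjugate by $\delta$. Let $N\in\F_q[x]$ be irreducible of even degree $r$, and put
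\[
\Gamma=\bG(F)\cap\Oo,\qquad\Gamma(N)=\bG(F)\cap(1+N\Oo),\qquad X=\Gamma(N)\backslash T .
\]

\begin{proof}[Proof of Proposition~\ref{prop:X}(i) and (ii)]
Since $\bG$ is anisotropic, $\Gamma\backslash T$ is finite. For large $r$ the ring $\Oo/N\Oo$ is the product of two copies of $M_4(\F_{q^r})$, exchanged by $*$. So $\Gamma/\Gamma(N)$ embeds in $SL_4(\F_{q^r})$, and $|X|\le Cq^{15r}$.

Let $1\ne\gamma\in\Gamma(N)$, let $M$ be a vertex, and let $\ell$ be the distance from $M$ to $\gamma M$. Half of the steps on the path from $M$ to $\gamma M$ enlarge the lattice, each by length one. So $(M+\gamma M)/M$ has length at most $\ell/2$. As $(\gamma-1)M\subset M+\gamma M$, the determinant $\Nrd(\gamma-1)$ has a pole of order at most $\ell/2$ at $v$. On the other hand it lies in $N^4\F_{q^2}[x]$, and it is non-zero because $\Dd$ is a division algebra. Hence $\ell\ge8r$. So $\Gamma(N)$ acts freely, and $X$ is $\Delta$-regular of girth at least $8r$.

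Finally, $\delta$ normalizes $\Gamma(N)$, so $\theta$ descends to $X$.
\end{proof}

\subsection{The spectral gap}

We use the restriction method of Burger and Sarnak \cite{BS}; see \cite{CU} for its $p$-adic form. We give the argument in the case we need.

The centralizer of $\sqrt P$ in $\Dd$ is a quaternion division algebra over $E(\sqrt P)$, stable under $*$. By \cite[Proposition~2.22]{KMRT}, its special unitary group is the norm one group of a quaternion division algebra $Q$ over $F'=F(\sqrt P)$. We view it as an $F$-subgroup $\bH$ of $\bG$. Then
\[
\bH(F_v)=S\times SU(V_2),\qquad S=SU(V_1)\simeq SL_2(F_v),
\]
and $S$ corresponds to a place of $F'$ at which $Q$ splits.

Let $M_1\subset V_1$ be the lattice spanned by a hyperbolic basis, and let $K_S\simeq SL_2(\F_q[[\pi]])$ be its stabilizer in $S$. In this basis put $a=\operatorname{diag}(\pi,\pi^{-1})$. In any unitary representation of $S$, let $\sB$ be the self-adjoint operator obtained by averaging over $K_SaK_S$.

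In the regular representation, $\sB$ vanishes on the complement of the $K_S$-fixed vectors. On those vectors it acts as the average over spheres of radius $2$ in the $(q+1)$-regular tree. Its norm is therefore at most $\beta:=3/q$, and the same bound holds in every tempered representation.

\begin{Lem}\label{lem:H}
Every locally constant function $f$ on $\bH(F)\backslash\bH(\A)$ satisfies
\begin{equation}\label{eq:B}
\|\sB(1-\sB)f\|\le\beta\,\|(1-\sB)f\| .
\end{equation}
\end{Lem}

\begin{proof}
Let $\varpi$ be an id\`ele of $F'$ of non-zero degree. The space $\bH(F)\backslash\bH(\A)$ is a closed subspace of the compact space $Q^\times\backslash(Q\otimes\A_{F'})^\times/\varpi^{\mathbb Z}$. Extend $f$ to a locally constant function on the larger space. By Theorem~\ref{th:JL}, the extension is a finite sum of eigenfunctions of $\sB$ with eigenvalues in $\{1\}\cup[-\beta,\beta]$. Restriction commutes with $S$, so $f$ is such a sum too. This gives \eqref{eq:B}.
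\end{proof}

Put $\Xx=\bG(F)\backslash\bG(\A)$, a compact space with an invariant probability measure. By strong approximation \cite{Pr}, $\bG(F)\bG(F_u)$ is dense in $\bG(\A)$ whenever $\bG(F_u)$ is non-compact.

\begin{Lem}\label{lem:G}
On the functions of mean zero in $L^2(\Xx)$ one has $\|\sB\|\le\beta$.
\end{Lem}

\begin{proof}
Let $f$ be locally constant on $\Xx$, and put
\[
\phi=\beta^2|(1-\sB)f|^2-|\sB(1-\sB)f|^2 .
\]
Fix a place $u\ne v$ with $\bG(F_u)$ non-compact. Every $g\in\bG(F_u)$ commutes with $S$. Applying Lemma~\ref{lem:H} to $h\mapsto f(hg)$ therefore gives
\begin{equation}\label{eq:pos}
\int_{\bH(F)\backslash\bH(\A)}\phi(hg)\,dh\ge0 .
\end{equation}

The function $\phi$ is invariant under some open compact subgroup $K=\prod K_y$, and $\Xx/K$ is finite. By strong approximation, there is a compactly supported, bi-$K_u$-invariant probability measure $\mu$ on $\bG(F_u)$ whose random walk on $\Xx/K$ has all transition probabilities positive. This walk preserves the invariant measure. Hence
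\[
\int\phi(hg)\,d\mu^{*k}(g)\longrightarrow\int_\Xx\phi\qquad(k\to\infty),
\]
uniformly in $h$. With \eqref{eq:pos} this gives $\int_\Xx\phi\ge0$. So \eqref{eq:B} holds on $L^2(\Xx)$, and $\|\sB\|\le\beta$ on the orthogonal complement of $\ker(1-\sB)$.

A vector fixed by $\sB$ is fixed by $K_SaK_S$, hence by the non-compact group $S$. By the Howe--Moore theorem \cite{HM} it is fixed by $\bG(F_v)$. By strong approximation it is constant.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:X}(iii)]
Let $M_2\subset V_2$ be the lattice with $M_2^\vee/M_2$ of length one. Then $M_0=M_1\oplus M_2$ is a vertex of type $1$, and its stabilizer $K_v$ contains $K_S$. The lattice $M_0\cap aM_0$ is a vertex of type $3$, so $aM_0$ is at distance $2$ from $M_0$.

By strong approximation, the functions on the type $1$ vertices of $X$ are the functions on $\Xx$ that are invariant under $K_v$ and under the congruence subgroup of level $N$ outside $v$. Let $\lambda\ne\pm\Delta$ be a non-zero eigenvalue of $X$. Restrict an eigenfunction to the vertices of type $1$, and normalize it to a function $f\in L^2(\Xx)$ of norm $1$. Then $f$ has mean zero. Since $K_v$ is transitive on the sphere of radius $2$ around $M_0$,
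\[
\frac{\lambda^2-\Delta}{\Delta(\Delta-1)}=\langle af,f\rangle=\langle\sB f,f\rangle\le\frac3q .
\]
Thus $\lambda^2\le4\Delta^2/q$.
\end{proof}

\subsection{Removal of the odd cycles and final proof}

We now prove Theorem~\ref{th:2}. Fix $\eta>0$ with $6\eta\le\min(\varepsilon,\frac12)$. Let $q_0$ be a power of $2$ with $2/\sqrt{q_0}\le\eta$, and put $\rho=q_0+1$. Below, $J$ denotes an all-ones matrix of the appropriate size.

Choose $k$ and a symmetric colouring $\varphi:\{1,\dots,k\}^2\to\{1,\dots,\rho\}$ such that the indicator matrix $C_i$ of each colour satisfies
\begin{equation}\label{eq:colour}
\|C_i-J/\rho\|\le\eta k/\rho .
\end{equation}
For large $k$ a random symmetric colouring has this property, because the expected trace of $(C_i-J/\rho)^4$ is $O(k^3)$. The numbers $q_0,\rho,k$ depend only on $\varepsilon$.

For large $d$ there is an odd prime $q$ with $d\le q^3\le(1+\eta)d$ and $2\rho k^2/\sqrt q\le\eta$. Let $X$ be given by Proposition~\ref{prop:X}, with $r$ large.

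\paragraph{Folding}
Let $\mathcal V$ be one side of $X$, and $n=|\mathcal V|$. For $y,y'\in\mathcal V$ put $Z(y,y')=1$ if $y$ is adjacent to $\theta y'$, and $Z(y,y')=0$ otherwise. The matrix $Z$ is symmetric with row sums $\Delta$. Its diagonal need not vanish. Its eigenfunctions are the restrictions of the $\theta$-invariant eigenfunctions of $X$, and the eigenfunction of $X$ for $-\Delta$ is not $\theta$-invariant. Therefore
\[
Z=\frac\Delta nJ+W,\qquad\|W\|\le2\Delta/\sqrt q .
\]

Divide $\mathcal V$ into $k$ classes of size at most $2n/k$. Give each pair $(y,y')$ the colour $\varphi(y,y')$ that $\varphi$ assigns to their classes. Let $Z_i$ consist of the entries of $Z$ of colour $i$. Each of the $k^2$ blocks of $W$ has norm at most $\|W\|$, so \eqref{eq:colour} gives
\begin{equation}\label{eq:Zi}
\Bigl\|Z_i-\frac\Delta{\rho n}J\Bigr\|\le\frac\Delta n\cdot\frac{2n}k\cdot\frac{\eta k}\rho+k^2\|W\|\le\frac{3\eta\Delta}\rho .
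\end{equation}

\paragraph{The cover}
Apply Proposition~\ref{prop:main}(ii) with $q_0$ and $s=r+1$. We obtain a Cayley graph $G_0$, on a group $\Omega$ generated by involutions $g_1,\dots,g_\rho$, with
\[
\girth(G_0)>8r,\qquad|\Omega|\le q_0^{6r+6},\qquad\lambda(G_0)\le2\sqrt{q_0}\le\eta\rho .
\]
Let $Y$ be the graph on $\mathcal V\times\Omega$ in which $(y,h)$ is joined to $(y',hg_{\varphi(y,y')})$ whenever $Z(y,y')=1$. It is simple and $\Delta$-regular, and its order is even.

Consider a cycle $(y_0,h_0),\dots,(y_\ell,h_\ell)=(y_0,h_0)$ in $Y$. If $\ell$ is odd, then $h_0,\dots,h_\ell$ is a closed walk of odd length in $G_0$, so $\ell>8r$. Suppose that $\ell$ is even. Distinct neighbours of a vertex of $Y$ have distinct first coordinates. Hence $y_0,\theta y_1,y_2,\theta y_3,\dots,y_\ell$ is a closed non-backtracking walk in $X$, and $\ell\ge8r$. Thus
\[
\girth(Y)\ge8r,\qquad|Y|\le Cq^{15r}q_0^{6r+6}.
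\]

Let $U_i$ be the permutation matrix of right multiplication by $g_i$. The adjacency matrix of $Y$ is $\sum_iZ_i\otimes U_i$. By \eqref{eq:Zi}, it differs by at most $3\eta\Delta$ in norm from $\frac\Delta{\rho n}J\otimes\sum_iU_i$. On the functions of sum zero, this last matrix has norm $\Delta\lambda(G_0)/\rho\le\eta\Delta$. Hence $\lambda(Y)\le4\eta\Delta$.

\paragraph{Adjusting the degree}
As $\Delta$ is even, Petersen's theorem lets us delete $2$-factors from $Y$ until the degree is $d+1$ or $d+2$. In the second case we also delete a perfect matching. One exists because the order is even and the degree exceeds $\lambda$ by at least $2$ \cite[Theorem~4.3]{KS}. The resulting $(d+1)$-regular graph $G$ satisfies
\[
\lambda(G)\le4\eta\Delta+(q^3-d)\le6\eta d\le\varepsilon d .
\]
As $r\to\infty$,
\[
\liminf\frac{\girth(G)}{\log_d|G|}\ge\frac{8\log d}{15\log q+6\log q_0}.
\]
Since $q_0$ is fixed and $q^3\le(1+\eta)d$, the right-hand side exceeds $\frac85-\varepsilon$ for all large $d$. This proves Theorem~\ref{th:2}.\qed

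\section*{Concluding remarks}

\paragraph{Relation to earlier work}
The generators and the spectral argument of Section~\ref{sec:2} are those of Morgenstern \cite{Mo}, and the passage to arbitrary degree follows Dahan \cite{Da}. The new ingredient in Theorem~\ref{th:1} is the treatment of odd cycles, which depends sharply on the level. For $q$ odd and $a\ge1$ one has $s_1^{p^a}=1+\tau^{p^a}$, so the graph of level $\tau^{p^a}A$ has girth at most $p^a$. By Proposition~\ref{prop:main}, the graph of the next level $\tau^{p^a+1}A$ has girth at least $2p^a+1$.

For Theorem~\ref{th:2}, unitary groups of division algebras were used as a source of graphs in \cite{BC}, and polarity quotients of graphs without short even cycles appear in \cite{LUW}. Taking a product with a graph of large odd girth is also a familiar device. It is cheap here because the auxiliary graph $G_0$ may have much smaller degree than $X$.

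\paragraph{What remains open}
The graphs of Theorem~\ref{th:2} are far from Ramanujan, and we do not know whether non-bipartite Ramanujan graphs can have constant greater than $\frac43$. Nor do we know whether the original non-bipartite graphs of \cite{LPS} have girth $(\frac43-o(1))\log_p|G|$ for most prime moduli. Finally, Corollary~\ref{cor} does not reach the bound $k^{(1+o(1))g}$ that Erd\H os \cite{Er} obtained by a random construction.

\end{document}
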